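# The Hamiltonian Langlands dual of every symmetric variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Hamiltonian Langlands dual, that is, the spectrum of the Plancherel algebra, for every real reductive group and its symmetric variety. It is Whittaker induced from a product of at most two explicit covers of nilpotent orbit closures. This proves the Plancherel algebra conjecture of Ben-Zvi, Sakellaridis and Venkatesh, and the derived Satake equivalence they predict, for all symmetric varieties $G/G^\theta$ in the scope of their conjecture. It also determines the dual in the remaining cases, where it is singular. For example, the dual of split $E_8$ is the square of the model nilpotent orbit.

## 1. Introduction

### 1.1. The problem and previous results

Let $G$ be a connected complex reductive group with an involution $\theta$. Put $K=(G^\theta)^\circ$ and $X=G/K$, and let $G_{\mathbb R}$ be the corresponding real form. Write $\mathcal K=\mathbb C((t))$ and $\mathcal O=\mathbb C[[t]]$.

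Nadler [N1] showed that the $K(\mathcal K)$-orbits on the affine Grassmannian $\mathrm{Gr}_G$ are indexed and ordered like highest weights. The problem behind this result is to describe the sheaves along these orbits in terms of the dual group $\check G$.

Let $L_\lambda$ denote the irreducible representation of highest weight $\lambda$. Let $\mathcal R=\bigoplus_\lambda \mathrm{IC}_\lambda\otimes L_\lambda^*$ be the regular sheaf on $\mathrm{Gr}_G$, and let $\delta_X$ be the basic sheaf, supported on $X(\mathcal O)\subset X(\mathcal K)$. The *Plancherel algebra* [BZSV, §8] is
$$\mathcal A_X=\mathrm{Ext}^*_{G(\mathcal O)}(\delta_X,\mathcal R\star\delta_X)=H^*_{K(\mathcal O)}(\mathrm{Gr}_K,i^!\mathcal R),\qquad i:\mathrm{Gr}_K\hookrightarrow \mathrm{Gr}_G .$$
The second expression comes from base change, and its product is convolution. With the usual sign convention of geometric Satake, $\mathcal A_X$ is commutative [BFN]. The *Hamiltonian dual* of $X$ is $\check M_X=\operatorname{Spec}\mathcal A_X$.

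When $K=G^\theta$, Chen and Nadler [CN, Theorems 1.1 and 13.5], using the formality theorem of Chen and Yi [CY], proved the following.

> **(CN)** There is an equivalence $D^b_{G(\mathcal O)}(X(\mathcal K))\simeq D^b_{G_{\mathbb R}(\mathcal O_{\mathbb R})}(\mathrm{Gr}_{\mathbb R})$. The thick subcategory generated by the Hecke translates of $\delta_X$ is equivalent to the category $\mathrm{Perf}^{\check G}(\check M_X)$ of equivariant perfect dg-modules over $\mathcal A_X$, taken with zero differential.

They ask for a description of $\check M_X$. Ben-Zvi, Sakellaridis and Venkatesh conjecture one when the generic stabilizer of a Borel subgroup on $X$ is connected [BZSV, Conjecture 8.1.8]. Among symmetric varieties, the conjecture was known for:

- complex groups, by Bezrukavnikov and Finkelberg [BF];
- $GL_n(\mathbb H)$, by Chen, Macerato, Nadler and O'Brien [CMNO];
- $\mathfrak{so}(1,2n-1)$ and $\mathfrak e_{6(-26)}$, by Chen and O'Brien [CO];
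- $U(p,q)$, by Chen, Devalapurkar, Macerato and Nadler [CDMN], who announce work on the other Hermitian cases of the conjecture.

Devalapurkar [De] treats rank one under an additional hypothesis. The connectedness assumption excludes $SL_n(\mathbb R)$ for $n\ge3$, most $SO(p,q)$, and all split exceptional groups. For these, [BZSV] makes no prediction.

### 1.2. Results

Throughout, *degree* means half the cohomological degree, or half the $\mathbb G_m$-weight. Thus moment maps have degree 1.

For a nilpotent orbit with universal cover $\widetilde{\mathbb O}$, the variety $\operatorname{Spec}\mathbb C[\widetilde{\mathbb O}]$ is a graded Hamiltonian variety [BK]. We define *model varieties* $\mathbb M$ from the following orbits:

- for $\mathbb M(A_{N-1})$ and $\mathbb M(B_p)$, the square-zero matrices of maximal rank in $\mathfrak{sl}_N$ and $\mathfrak{so}_{2p+1}$;
- for $\mathbb M(C_r)=\mathbb C^{2r}$ and $\mathbb M(F_4)$, the minimal orbit;
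- for $\mathbb M(E_6),\mathbb M(E_7),\mathbb M(E_8)$, the orbits $3A_1,4A_1,4A_1$.

We also put $\mathbb M(D_p)=\mathbb M(B_p)$ and $\mathbb M(G_2)=\mathbb M(B_3)$, with the restricted actions.

Let $A\subset G$ be a maximal $\theta$-split torus. Let $(e,h,f)$ be a principal triple in the Levi subalgebra of $\check{\mathfrak g}$ dual to $Z_G(A)$. Let $\Gamma\subset\check G$ be the image of the dual group of $X$; it centralizes this triple [N2, KS]. Identify $\check{\mathfrak g}$ with $\check{\mathfrak g}^*$, and put $E=\check{\mathfrak g}^e\cap(\operatorname{Lie}\Gamma)^\perp$.

The *Whittaker induction* of a graded Hamiltonian $\Gamma$-variety $S$ is the reduction of $\check G\times(f+\check{\mathfrak g}^e)\times S$ by $\Gamma$. Explicitly,
$$Y=\check G\times^\Gamma V,\qquad V=S\times E,\qquad \mu[g,s,\eta]=g\cdot(f+\mu_S(s)+\eta).\tag{1}$$
Coordinates on the part of $E$ of $h$-weight $j$ have degree $1+j/2$. The group $\mathbb G_m$ acts on the factor $\check G$ by right translation through $h$.

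**Theorem A.** *Let $G$ be adjoint and $\mathfrak g_{\mathbb R}$ simple. Then $\check M_X$ is isomorphic, as a graded Hamiltonian $\check G$-variety, to the Whittaker induction of the variety $S$ in the following table.*

In the table $k>0$. For symplectic $\Gamma$, the symbol $U$ is the standard representation and $\wedge^2_0=\wedge^2U/\mathbb C$. A superscript $(d)$ gives the degree of the coordinates. The symbol $[d_1,d_2,\dots]$ is a sum of trivial representations with those degrees. The last column is just the decomposition of $\check{\mathfrak g}$ under $\Gamma\times SL_2$, recorded for later use.

| Family | $\mathfrak g_{\mathbb R}$ | $\Gamma$ | $e$ | $S$ | $E$ |
|---|---|---|---|---|---|
| I | compact | $1$ | principal | pt | [degrees of $W$] |
| I | complex $\mathfrak h$ | $\check H$ | $0$ | pt | $\mathrm{ad}^{(1)}$ |
| I | $\mathfrak{sl}_r(\mathbb H)$ | $SL_r$ | $(2^r)$ | pt | $\mathrm{ad}^{(2)}+[2]$ |
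| I | $\mathfrak e_{6(-26)}$ | $SL_3$ | $D_4$ | pt | $\mathrm{ad}^{(4)}+[2,6]$ |
| II | $\mathfrak{su}(r,r)$ | $Sp_{2r}$ | $0$ | $U^2$ | $(\wedge^2_0)^{(1)}$ |
| II | $\mathfrak{su}(r,r+k)$ | $Sp_{2r}$ | $(k,1^{2r})$ | pt | $(\wedge^2_0)^{(1)}+2U^{((k+1)/2)}+[1,\dots,k]$ |
| II | $\mathfrak{sp}(r,r)$ | $Sp_{2r}$ | $(2^{2r},1)$ | $U$ | $(\wedge^2_0)^{(2)}+U^{(3/2)}+[2]$ |
| II | $\mathfrak{sp}(r,r+k)$ | $Sp_{2r}$ | $(2k+1,2^{2r})$ | pt | $(\wedge^2_0)^{(2)}+U^{(k+1/2)}+U^{(k+3/2)}+[2]+[2,4,\dots,2k]$ |
| II | $\mathfrak{so}^*(4r)$ | $Sp_{2r}$ | $(2^{2r})$ | $U^2$ | $(\wedge^2_0)^{(2)}+[2]$ |
| II | $\mathfrak{so}^*(4r+2)$ | $Sp_{2r}$ | $(2^{2r},1^2)$ | pt | $(\wedge^2_0)^{(2)}+2U^{(3/2)}+[1,2]$ |
| II | $\mathfrak e_{6(-14)}$ | $Sp_4$ | $A_3$ | pt | $(\wedge^2_0)^{(3)}+2U^{(5/2)}+[1,2,4]$ |
| II | $\mathfrak e_{7(-25)}$ | $Sp_6$ | $D_4$ | $U^2$ | $(\wedge^2_0)^{(4)}+[2,6]$ |
| II | $\mathfrak f_{4(-20)}$ | $Sp_2$ | $C_3$ | pt | $U^{(5/2)}+U^{(11/2)}+[2,4,6]$ |
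| II | $\mathfrak{so}(p,p+k)$, $k$ even | $Spin_{2p+1}$ | $(k-1,1^{2p+1})$ | $\mathbb M(B_p)^2$ | $(\mathbb C^{2p+1})^{(k/2)}+[2,4,\dots,k-2]$ |
| II | $\mathfrak e_{6(2)}$ | $F_4$ | $0$ | $\mathbb M(F_4)^2$ | $\mathbf{26}^{(1)}$ |
| II | $\mathfrak e_{7(-5)}$ | $F_4$ | $(3A_1)''$ | $\mathbb M(F_4)^2$ | $\mathbf{26}^{(2)}+[2]$ |
| II | $\mathfrak e_{8(-24)}$ | $F_4$ | $D_4$ | $\mathbb M(F_4)^2$ | $\mathbf{26}^{(4)}+[2,6]$ |
| III | split, type $A,D,E,G$ | $\check G$ | $0$ | $\mathbb M(\check G)^2$ | $0$ |
| IV | $\mathfrak{so}(p,p+1)$ | $Sp_{2p}$ | $0$ | $\mathbb M(A_{2p-1})\times U$ | $0$ |
| IV | $\mathfrak{so}(p,p+k)$, $k\ge3$ odd | $Sp_{2p}$ | $(k-1,1^{2p})$ | $\mathbb M(A_{2p-1})$ | $U^{(k/2)}+[2,4,\dots,k-1]$ |
| IV | $\mathfrak{sp}_{2p}(\mathbb R)$ | $Spin_{2p+1}$ | $0$ | $\mathbb M(B_{p+1})\times\mathbb M(B_p)$ | $0$ |
| IV | $\mathfrak f_{4(4)}$ | $F_4$ | $0$ | $\mathbb M(E_6)\times\mathbb M(F_4)$ | $0$ |

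Theorem A determines $\check M_X$ for every reductive $G$. To see this, put $G'=G_{\rm ad}\times G/[G,G]$, with corresponding $K'$ and $X'$. Since $\mathrm{Gr}_K=\mathrm{Gr}_{K'}\cap\mathrm{Gr}_G$, the definition gives
$$\check M_X=\check M_{X'}/\ker(\check G'\to\check G).\tag{2}$$
The construction respects products, and for a torus it gives $T^*\check K$.

**Theorem B.** *Let $G$ be reductive, and suppose that the generic Borel stabilizer on $X$ is connected. Then $\check M_X$ is the hyperspherical variety $\check G\times^{\check G_X}V_X$ predicted in [BZSV]. If moreover $K=G^\theta$, there are equivalences*
$$D^b_{G(\mathcal O)}(X(\mathcal K))\simeq D^b_{G_{\mathbb R}(\mathcal O_{\mathbb R})}(\mathrm{Gr}_{\mathbb R})\simeq \mathrm{Perf}^{\check G}(\check G\times^{\check G_X}V_X)$$
*compatible with the Hecke action of $\mathrm{Rep}(\check G)$.*

When the Borel stabilizer is disconnected, Theorem A and (CN) describe the subcategory generated by $\delta_X$. We do not describe the rest of the category in that case. Nor do we treat factorization structures.

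The main tool is a recognition theorem (§3), which characterizes $\check M_X$ by its invariant theory in codimension one. Sections 4–8 verify its hypotheses. We use the standard tables of nilpotent orbits [CM] and Luna's slice theorem freely.

## 2. Regular centralizers

Let $T_K\subset K$ be a maximal torus, with Lie algebra $\mathfrak s$ of dimension $n$. Then $T=Z_G(T_K)$ is a maximal torus of $G$. The subspace $\mathfrak s$ contains regular elements, and its normalizer in the Weyl group $W$ is $W^\theta$. The group
$$D=\ker(\check T\to\check T_K)$$
is connected.

Put $\mathfrak c=\mathfrak t/W$ and $\mathfrak c_K=\mathfrak s/W_K$. Let $\kappa:\mathfrak c\to\check{\mathfrak g}^*$ be the Kostant section, and let $J\subset\check G\times\mathfrak c$ be its centralizer. Define $J_K\to\mathfrak c_K$ in the same way for $\check K$. We use two known facts.

**(J1)** [BFM, BF, YZ] There are graded algebra isomorphisms $H_*^G(\mathrm{Gr}_G)=\mathbb C[J]$ and $H_G^*(\mathrm{Gr}_G,\mathcal R)=\mathbb C[\check G\times\mathfrak c]$. The moment map is $(g,c)\mapsto g\kappa(c)$. Over regular points of $\mathfrak t$ we have $J=\check T$, and localization to fixed points gives the $\check T$-weight decompositions. In particular, $i$ induces a homomorphism $J\to J_K$ over $\mathfrak c_K$ which is generically $\check T\to\check T/D$.

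**(J2)** [Ng, §§2.4, 4.13] The group scheme $J_K$ is smooth and affine, with $\operatorname{Lie}J_K=T^*\mathfrak c_K$. Its local sections are the $W_K$-equivariant maps from the pulled-back cover $\mathfrak s\to\mathfrak c_K$ to $\check T_K$ that send each root hyperplane $\{\alpha=0\}$ into $\ker\check\alpha$. Its fibre under $t\in\mathfrak s$ is the product of a unipotent group and a diagonalizable group with character group $\pi_1(Z_K(t))$.

The next formula appears in work of Devalapurkar [De] and Ginzburg [Gi]. We include a proof.

**Proposition 2.1.** *We have $\mathcal A_X=\mathbb C[\check G\times J_K]^J$, where $j\cdot(g,z)=(gj^{-1},jz)$.*

*Proof.* The graph $\mathrm{Gr}_K\to\mathrm{Gr}_K\times\mathrm{Gr}_G$ of $i$ comes from a homomorphism of groups. So pushforward along it is an algebra homomorphism
$$\mathcal A_X\to H^*_K(\mathrm{Gr}_K\times\mathrm{Gr}_G,\omega\boxtimes\mathcal R)=\mathbb C[\check G\times J_K].$$
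We claim that it is injective, with cokernel torsion-free over $\mathfrak c_K$.

We may work $T_K$-equivariantly. Filter $\mathrm{Gr}_K$ by Iwahori orbits; by parity, this filters both sides. Over the orbit through $t^\nu$, a section of the orbit map untwists the graph. The associated graded maps are therefore shifts of
$$H^*_{T_K}(i_\nu^!\mathrm{IC}_\lambda)\to H^*_{T_K}(\mathrm{Gr}_G,\mathrm{IC}_\lambda),$$
where $i_\nu$ is the inclusion of the point $t^\nu$.

Both modules are free, so it suffices to prove injectivity non-equivariantly. Dually, intersection cohomology must surject onto the stalk. The stalk is pure, and it equals the intersection cohomology of a contracting open neighbourhood. Restriction from a projective variety to an open subset surjects onto the part of lowest weight. This proves the claim.

The $T_K$-fixed points of $\mathrm{Gr}_G$ are the $t^\nu$. So generically the map is
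$$\bigoplus_{\nu\in X_*(T_K)}L_\lambda(\nu)\to\mathbb C[\check T_K]\otimes L_\lambda,\qquad v\mapsto e^\nu\otimes v,$$
whose image is the space of $\check T$-invariants. Thus $\mathcal A_X$ and the $J$-invariants are saturated submodules that agree generically. They are equal. ∎

## 3. The recognition theorem

From here through §7, $G$ is adjoint and $\mathfrak g_{\mathbb R}$ is simple and different from $\mathfrak{sl}_{2m+1}(\mathbb R)$. That case is treated in §8.2.

The exclusion has the following effect. Suppose $t$ is a general point of a hypersurface in $\mathfrak s$. Then the root system $\Phi_t$ of $Z_G(t)$ is empty, or $A_1$, or $A_1\times A_1$ with the factors exchanged by $\theta$. The last case occurs only if $\mathfrak s\ne\mathfrak t$.

Let $Y$ be an irreducible normal affine $\check G\times\mathbb G_m$-variety. Suppose it has an invariant symplectic form $\omega$ on its smooth locus and a moment map $\mu$, both of degree 1. Let $\pi:Y\to Q=Y/\!/\check G$ be the quotient. Consider four conditions.

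**(a)** $Q\cong\mathfrak s/W'$ as graded varieties over $\mathfrak c$, for a reflection subgroup $W'\subset W^\theta$. The general fibre of $\pi$ is $\check G/D$.

**(b)** No divisor of $Y$ maps into a subset of $Q$ of codimension two. Outside such a subset, each fibre of $\pi$ is irreducible and contains a smooth point of $\pi$.

**(c)** $W'$ is conjugate to $W_K$ in $W^\theta$.

**(d)** Some graded Hamiltonian automorphism $\tau$ of $Y$, possibly twisted by an automorphism of $\check G$, acts by $-1$ on the invariants of degree 1.

**Lemma 3.1.** *Assume (a) and (b). Then $Y_{\rm reg}=\mu^{-1}(\check{\mathfrak g}^*_{\rm reg})$ has complement of codimension at least two.*

*Proof.* Let $\widetilde Y\to\mathfrak s$ be the base change of the smooth locus of $\pi$. Let $\widetilde{\mathfrak g}\to\mathfrak t$ be the Grothendieck–Springer family of $\check G$, a family of symplectic manifolds. Over regular elements of $\mathfrak s$, the map $\mu$ lifts to $\widetilde\mu:\widetilde Y\to\widetilde{\mathfrak g}$. By properness, the lift extends outside codimension two.

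General fibres of $\widetilde Y\to\mathfrak s$ are orbits, so on them $\widetilde\mu$ pulls the symplectic form back to $\omega$. By continuity, this holds on all fibres, wherever $\widetilde\mu$ is defined.

A fibre has codimension $n$ in $Y$. So $\omega$ has rank at least $\dim Y-2n=\dim\check G/\check T$ on it, and $\widetilde\mu$ is a submersion on fibres. Regular elements are dense in every fibre of $\widetilde{\mathfrak g}\to\mathfrak t$. Hence every invariant divisor of $Y$ meets $Y_{\rm reg}$. ∎

**Theorem 3.2.** *If (a)–(d) hold, then $Y\cong\check M_X$ as graded Hamiltonian varieties.*

*Proof.* Identify $Q$ with $\mathfrak c_K$, and put $Z=\mu^{-1}(\kappa(\mathfrak c))$. The map $\check G\times Z\to Y_{\rm reg}$ is a $J$-torsor. So $Z$ is normal and affine, and Lemma 3.1 gives
$$\mathbb C[Y]=\mathbb C[\check G\times Z]^J .$$
By Proposition 2.1, we need a graded $J$-equivariant isomorphism $Z\cong J_K$.

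At a general point, the Lie algebra of the stabilizer is the annihilator of the image of $d\mu$. So by (a), $Z$ is generically a torsor under $\check T/D=J_K$.

*Step 1: $Z$ is a $J_K$-torsor outside codimension two.* Let $\Omega\subset\mathfrak c_K$ be the image of the smooth locus of $Z\to\mathfrak c_K$. Its complement has codimension at least two. Étale locally on $\Omega$, choose a section $\sigma$ through the smooth locus. It defines a $J$-equivariant birational map
$$\phi:J_K\dashrightarrow Z,\qquad j\mapsto j\sigma .$$

For $u\in\mathbb C[\mathfrak c_K]$, the element $du\in\operatorname{Lie}J_K$ acts generically as the Hamiltonian vector field of $\pi^*u$. This is the moment map equation when $u$ comes from $\mathfrak c$, and such differentials span generically.

These vector fields are regular, commute, and are tangent to the fibres of $Z$. Along $\sigma$ they give a basis of the vertical tangent space, because $\pi$ is smooth there. Their flows therefore extend $\phi$ to a local biholomorphism along the identity section. So $\phi$ is an open immersion near that section.

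Now let $c$ be a general point of a divisor in $\Omega$. By (b), $J_c$ permutes the irreducible components of $Z_c$ transitively.

It also permutes the components of $J_{K,c}$ transitively. Off the root hyperplanes of $K$, this fibre is connected. On such a hyperplane, by (J2), it suffices that $\pi_1(Z_K(t))\to\pi_1(Z_G(t))$ be injective. This holds because $X_*(T_K)=X_*(T)^\theta$, and because the coroot of $Z_K(t)$ generates the $\theta$-fixed part of the coroot lattice of $\Phi_t$.

By equivariance, $\phi$ is an isomorphism in codimension one on both sides. Both sides are normal and affine over the base, so $\phi$ is an isomorphism.

*Step 2: the torsor is trivial.* The argument is in the spirit of Knop's vanishing theorem [Kn]. Let $\widetilde\Omega\subset\mathfrak s$ be the preimage of $\Omega$. By (J2), $Z$ induces a $W_K$-equivariant $\check T_K$-torsor $P$ on $\widetilde\Omega$. On each root hyperplane it also induces a $\ker\check\alpha$-subtorsor $P_\alpha$, which is fixed pointwise by $s_\alpha$. Sections of $Z$ are the invariant sections of $P$ that lie in every $P_\alpha$.

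The variety $\widetilde\Omega$ has trivial Picard group and only constant units. Hence $P=\widetilde\Omega\times\check T_K$, and $W_K$ acts on the second factor by constant affine transformations. The fixed locus of $s_\alpha$ in $\check T_K$ consists of at most two cosets of $\ker\check\alpha$. So $P_\alpha$ is a constant coset.

The simple coroots are linearly independent, so the cosets for simple $\alpha$ have a common point. The constant section through this point is $W_K$-invariant, and by equivariance it lies in every $P_\alpha$. Thus $Z\cong J_K$ over $\Omega$. By normality and (b), the isomorphism extends over $\mathfrak c_K$.

*Step 3: the grading.* The group $\mathbb G_m$ acts on $Z$ after the usual twist by the principal cocharacter. The sections of $Z$ form a torsor under $J_K(\mathfrak c_K)$, which is the centre of $\check K$. The Lie algebra of this centre is the space of invariants of degree 1, acting by Hamiltonian flows. So $\mathbb G_m$ acts on the sections by the flow of one such invariant $\ell$.

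After composing $\tau$ with an element of $\check G$, we may assume that its twist fixes the principal triple. Then $\tau$ preserves $Z$ and commutes with $\mathbb G_m$, so $\tau^*\ell=\ell$. By (d), $\ell=0$. Hence the isomorphism $Z\cong J_K$ is graded.

*Step 4: the bracket.* There is at most one invariant Poisson bracket on $Y$ of degree $-1$ with moment map $\mu$. Indeed, the difference of two such bivectors is tangent to the fibres of $\mu$. So it has the form $\sum a_{ij}\,\xi_i\wedge\xi_j$, where the $\xi_i$ are the Hamiltonian fields of the basic invariants.

The $\xi_i$ are independent outside codimension two, so the $a_{ij}$ are regular invariants. Every term then has degree at least $0$, and the difference vanishes. Thus the bracket of $Y$ agrees with the loop-rotation bracket on $\mathcal A_X$. ∎

## 4. The model varieties

We collect the properties that we need.

**(M1) Functions.** For $\Delta$ simply connected of type $A,D,E$ or $G$, the ring $\mathbb C[\mathbb M(\Delta)]$ is the sum of all self-dual irreducible representations, each occurring once [Mc, AHV, Co].

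The ring $\mathbb C[\mathbb M(B_p)]$ is the sum of the $L_\lambda$ with $\lambda=(a_1,a_1,a_2,a_2,\dots)$, each in degree $\sum a_i$. The last entry is $0$ if $p$ is odd, and spin weights occur if $p$ is even.

The degree of $L_\lambda$ in $\mathbb C[\mathbb M(\Delta)]$ is additive in $\lambda$. In Bourbaki's numbering it is as follows.

- $A_{N-1}$: degree $i$ for $\omega_i+\omega_{N-i}$ with $i<N/2$, and $N/4$ for $\omega_{N/2}$.
- $D_p$: degree $\lambda_1+\lambda_3+\cdots$, by branching from $B_p$.
- $G_2$: degrees $1,1$.
- $E_6$: degrees $1,2,3,4$ for $\omega_2,\ \omega_1+\omega_6,\ \omega_4,\ \omega_3+\omega_5$.
- $E_7$: degrees $\frac12(2,5,6,8,7,4,3)$.
- $E_8$: degrees $(2,4,5,7,6,4,3,1)$.

In type $E$ these values can be checked as follows. A maximal unipotent subgroup acts generically freely, so its moment map $\mathbb M\to\mathfrak u^*$ is dominant. Pulling back Kostant's semi-invariants [Ko] shows that the degree is $\frac12\sum_\beta\langle\lambda,\beta^\vee\rangle$, where $\beta$ runs over Kostant's cascade.

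**(M2) Shared orbits** [BK]. For $\Gamma$ of type $C_r,B_p,F_4$, the long-root subgroup is $\Delta=SL_2^r,\ Spin_{2p},\ Spin_8$ respectively. As a $\Delta$-variety, $\mathbb M(\Gamma)$ is $\mathbb M(\Delta)$. Also $\mathbb M(A_3)=\mathbb M(D_3)$. The entries of the table agree under the low-rank isomorphisms.

**(M3) Factoriality.** Outside type $A_{2m}$, the identity component of the stabilizer of the open orbit has no characters. The boundary has codimension at least two. Hence every product of these varieties with an affine space is factorial.

**(M4) A large smooth subset.** Define $\mathbb M^\circ$ to be all of $\mathbb M$ in type $C$. In types $A_{2m-1}$ and $B_{2m}$, let it be the open orbit together with the next stratum. In all other types, let it be the open orbit.

Along the added stratum, the orbit closure has transverse slice $\mathbb C^2/\pm1$ or $\mathbb C^4/\pm1$, and its double cover has slice $\mathbb C^2$ or $\mathbb C^4$. So $\mathbb M^\circ$ is smooth. Its complement has codimension $6$ for $E_7$, and at least $8$ in all other types except $A_{2m}$.

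For a cocharacter $\lambda$ and a virtual representation $N$, put $q_\lambda(N)=\operatorname{tr}(d\lambda^2\mid N)$. Let $\mathfrak h$ be the Lie algebra containing the orbit that defines $\mathbb M$. Let $\mathfrak d=\mathfrak h$ in the simply laced case. Otherwise let $\mathfrak d=\mathfrak h-E_0$, where $E_0=\wedge^2_0,\ \mathbb C^{2p+1},\ \mathbf{26}$ is the representation whose nonzero weights are the short roots.

**Lemma 4.1.** *Outside type $A_{2m}$, if $\lambda$ fixes $x\in\mathbb M^\circ$, then $2q_\lambda(T_x\mathbb M)\le q_\lambda(\mathfrak d)$.*

*Proof.* Put $\Psi(N)=S^2N-\wedge^2N-2N$. Then $q_\lambda(\Psi(N))=2q_\lambda(N)\ge0$. We show that, modulo zero weights of $\lambda$, the representation $\mathfrak d-2T_x\mathbb M$ is a sum of terms $\Psi(N)$. In type $C_r$ it is $\Psi(\mathbb C^{2r})$.

In the other types, choose an $\mathfrak{sl}_2$-triple through the image of $x$ that is centralized by $\lambda$. Write $\mathfrak h=\bigoplus M_j\otimes S^j\mathbb C^2$. The tangent space to the orbit is $T=\sum jM_j$, so
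$$\mathfrak h-2T=M_0-M_2-2M_3 .$$

In type $A_{2m-1}$ this vanishes on the open orbit. On the next stratum it is $\mathfrak{sl}_2$, and including the slice gives $\Psi(\mathbb C^2)$.

In type $B_p$, write $\mathbb C^{2p+1}=(N\otimes\mathbb C^2)\oplus N'$. Then $\mathfrak d-2T=\Psi(N)+\wedge^2N'-N'$. The last two terms cancel if $\dim N'$ is $1$ or $3$. If $\dim N'=5$, they combine with the slice to give $\Psi(\mathbb C^4)$.

In types $E_6,E_7,E_8$, the space $N=M_3$ is symplectic of dimension $2,6,8$, and $M_0-M_2\equiv S^2N-\wedge^2N$.

In type $F_4$, take $N=\mathbb C^6$. Then $M_0=S^2N$, $M_2=M_3=0$, and $\mathbf{26}\equiv\wedge^2N+2N$. ∎

## 5. Invariants: condition (a)

From now on, $Y=\check G\times^\Gamma V$ is the variety of Theorem A.

**Lemma 5.1.** *Let $X_1,X_2$ be affine spherical varieties for a semisimple group $\Delta$. Suppose that their highest weights are the dominant elements of saturated lattices $\Lambda_1\subset\Lambda_2$. Suppose that $\Lambda_2$ is stable under duality, and that $\Lambda_1$ consists of self-dual weights and contains a regular dominant one.*

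*Then $\mathbb C[X_1\times X_2]^\Delta$ has a basis of pairings $f_\lambda$, indexed by the dominant $\lambda\in\Lambda_1$. If these $\lambda$ form a free monoid, the pairings for its generators freely generate the ring. The general fibre of the quotient map is $\Delta/D_2$, where $D_j$ denotes the common kernel of $\Lambda_j$.*

*Proof.* The first statements follow from Schur's lemma and the fact that $f_\lambda f_\nu$ has leading term $f_{\lambda+\nu}$.

For the last, degenerate both varieties flatly to their horospherical contractions. Take $\lambda\in\Lambda_1$ regular and dominant. In the special fibre, the locus $f_\lambda\neq0$ is
$$\Delta\times^{T_\Delta}(T_\Delta/D_1\times T_\Delta/D_2).$$
It consists of closed orbits with stabilizer $D_2$.

By Luna's theorem on the total space of the degeneration, all stabilizers in a general quotient fibre of $X_1\times X_2$ are conjugate into $D_2$. That fibre has dimension
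$$\dim X_1+\dim X_2-\operatorname{rk}\Lambda_1=\dim\Delta/D_2 .$$
Since $D_2$ is connected, the fibre is $\Delta/D_2$. ∎

**Proposition 5.2.** *The ring $\mathbb C[V]^\Gamma$ is polynomial, and its degrees are those of $W_K$. The general fibre of $\pi$ is $\check G/D$.*

*Proof.* We drop the trivial summands of $E$, which simply add their degrees to the list.

*Family I.* This is Chevalley's theorem. The general stabilizer is a maximal torus of $\Gamma$. It equals $D$, because these real forms have only one class of Cartan subalgebras.

*Family III.* Apply Lemma 5.1 and (M1). For a split form, the self-dual weights of $\check G$ form $X_*(T_K)$, so the stabilizer is $D$. The degrees are twice those listed in (M1). These are the degrees of $\mathfrak{so}_N$, $\mathfrak{so}_p\oplus\mathfrak{so}_p$, $\mathfrak{so}_4$, $\mathfrak{sp}_8$, $\mathfrak{sl}_8$ and $\mathfrak{so}_{16}$ respectively.

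*Family IV.* Here $V=\mathbb M(\Delta)\times\mathbb M(\Gamma)$, with
$$(\Delta,\Gamma)=(SL_{2p},Sp_{2p}),\quad(Spin_{2p+2},Spin_{2p+1}),\quad(E_6,F_4).$$
We may instead let $\Delta$ act on $\mathbb M(\Delta)\times N$, where $N=\Delta\times^\Gamma\mathbb M(\Gamma)$. A general Borel subgroup of $\Delta$ meets $\Gamma$ in a Borel subgroup of its long-root subgroup. So $N$ is spherical by (M2). Its highest weights are found by branching.

- For $SL_{2p}$, each $\omega_i$ occurs, through a covariant that is constant or linear on $U$ according as $i$ is even or odd. Put $q=p+k$. For $0<i<p$ there is an invariant of degree $i$ if $i$ is even, and $i+k$ if $i$ is odd. The last generator $f_{\omega_p}$ has degree $p/2$ or $q/2$, whichever is an integer.
- For $Spin_{2p+2}$, all dominant weights occur if $p$ is even, and those with $\lambda_{p+1}=0$ occur if $p$ is odd. In both cases the weights common to the two factors are those with $\lambda_{p+1}=0$. Their degree on $N$ is $\lambda_2+\lambda_4+\cdots$. So $f_\lambda$ has degree $\sum\lambda_i$, and the degrees are $1,\dots,p$.
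- For $E_6$, the weights $\omega_1,\omega_6$ occur in degree $0$. The other fundamental representations are $\mathfrak e_6$, $\wedge^2\mathbf{27}$, its dual, and $\wedge^3\mathbf{27}$. Each contains $\mathfrak f_4$, so it occurs in degree $1$. The degrees are $2,2,4,6$.

In each case one of the two lattices is the full weight lattice. Lemma 5.1 gives the claim, with trivial general stabilizer.

*Family II.* Here $V=\mathbb M(\Gamma)^2\times E_0$, where we count copies of $U$ in $E$ as factors $\mathbb M(C_r)$. The general quotient fibre of $E_0$ is $\Gamma/\Delta$, with $\Delta$ the long-root subgroup. So (M2) and Family III give the statement about general fibres.

Consider the following invariants of $(x,y,v)\in V$.

- Type $C_r$, with $v$ a traceless self-adjoint operator: $\operatorname{tr}v^j$ for $2\le j\le r$, and $\langle x,v^jy\rangle$ for $0\le j<r$.
- Type $B_p$: $\langle v,v\rangle$, and for $0<2j<p$ the pairings $\langle x^{\wedge j},y^{\wedge j}\rangle$ and $\langle\iota_vx^{\wedge j},\iota_vy^{\wedge j}\rangle$. If $p$ is even, add $\langle\psi(x),\psi(y)\rangle$ and $\langle\psi(x),v\,\psi(y)\rangle$, where $\psi$ is the spinor covariant of degree $p/4$.
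- Type $F_4$: $\langle x,y\rangle$, $\operatorname{tr}v^2$, $\operatorname{tr}v^3$, and $\langle xv,m_v^j(yv)\rangle$ for $j=0,1,2$. Here $m_v$ is multiplication by $v$ in the exceptional Jordan algebra.

Let $P$ be the algebra they generate. We show that $P=\mathbb C[V]^\Gamma$ by localizing in two ways.

First fix a general $v$. The listed functions that involve $(x,y)$ become an invertible linear transform of the generators $f_\lambda$ of $\mathbb C[\mathbb M(\Delta)^2]^\Delta$. In types $C_r$ and $F_4$ this is a Vandermonde determinant, using $\mathfrak f_4=\mathbf{28}+\mathbf 8+\mathbf 8+\mathbf 8$. In type $B_p$ it follows from the splitting of $\wedge^{2j}$, and of the spin representation, into two summands. So the listed functions are algebraically independent, and every invariant lies in $P$ after inverting an element of $\mathbb C[E_0]^\Gamma$.

Next fix a general $(x,y)$. By factoriality, its orbit is dense in its quotient fibre. The identity component $H$ of its stabilizer acts on $E_0$ as follows.

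- Type $C_r$, $r\ge2$: $Sp_{2r-2}$ acts on $\wedge^2_0+2U+\mathbb C$.
- Type $F_4$: $Sp_6$ acts on $\wedge^2_0+2U$.
- Type $B_p$: put $a=\lfloor p/2\rfloor$ and $d=2p+1-4a\in\{1,3\}$. Then $SL_2^a\times SO_d$ acts on $\bigoplus_{i=1}^a(\mathbb C^2\otimes\mathbb C^2)\oplus\mathbb C^d$. This comes from simultaneously block-diagonalizing two skew forms. On the $i$-th block, $x$ and $y$ act as opposite nilpotents on the first tensor factor, and the $i$-th $SL_2$ acts on the second.

In each case, by induction on $r$, the ring $\mathbb C[E_0]^H$ is polynomial. Its degrees are the $v$-degrees of the listed functions that involve $v$. Those functions are independent, so they generate it. Hence every invariant lies in $P$ after inverting an element of $\mathbb C[\mathbb M(\Gamma)^2]^\Gamma$.

The two denominators involve disjoint sets of generators of $P$. So $\mathbb C[V]^\Gamma=P$.

The degrees can now be read from the table, and they are those of $W_K$. For example, $\mathbf{26}^{(d)}$ gives $2,\,2d,\,3d,\,2d+2,\,3d+2,\,4d+2$. Together with the trivial summands, these are the degrees of $A_5A_1$, $D_6A_1$, $E_7A_1$ for $d=1,2,4$. ∎

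**Corollary 5.3.** *Condition (a) holds, and $W'$ has the same degrees as $W_K$.*

*Proof.* The moment map of $D$ is locally constant on its fixed locus in the smooth part of $Y$. By homogeneity it vanishes there. So $\mu(Y)\subset\overline{\check G\mathfrak s}$. Both sides have dimension $\dim\check G/D$, so the image is dense. Since $\dim Q=n$, the map $Q\to\mathfrak c$ is generically finite onto its image, and all rational invariants Poisson commute.

We now apply a theorem of Losev [Lo, Theorems 1.2.5 and 1.2.7]. It concerns a normal, irreducible, affine, generically symplectic Hamiltonian variety with positively graded invariants and moment map of positive degree. It says that the regular invariants which are Poisson-central among rational invariants form the ring $\mathbb C[\mathfrak a]^{W'}$. Here $\mathfrak a\subset\mathfrak t$ is the subspace of general semisimple parts of $\mu$, and $W'\subset N_W(\mathfrak a)/Z_W(\mathfrak a)$.

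In our case $\mathfrak a=\mathfrak s$, so $Q=\mathfrak s/W'$. Since $Q$ is an affine space, $W'$ is a reflection group. ∎

## 6. Fibres in codimension one: condition (b)

**Proposition 6.1.** *Condition (b) holds.*

*Proof.* The variety $V$ is factorial, and $\Gamma$ is connected and semisimple. So the invariant prime divisors of $V$ are exactly the scheme-theoretic preimages of the prime divisors of $Q$. With generic smoothness, this proves everything except irreducibility of the fibres.

Let $c$ be a general point of a divisor in $Q$, lying under $t\in\mathfrak s$. Write $V$ as a product of model varieties $\mathbb M_j$ and a representation $E_1$, as in §5. Let $V^\circ$ be the product of the $\mathbb M_j^\circ$ and $E_1$.

*The fibre over $c$ lies in $V^\circ$.* The complement of $\check G\times^\Gamma V^\circ$ is a finite union of symplectic leaves. Suppose that one of them, $\Sigma$, dominates the divisor. Then $\mu(\Sigma)$ has dimension at least $\dim\check G/\check G_t+n-1$. The general fibre of $\mu|_\Sigma$ contains the flows of $n-1$ independent invariants. Therefore
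$$\operatorname{codim}\Sigma\le|\Phi_t|+2 .$$
The right side is at most $6$, and at most $4$ if $\mathfrak s=\mathfrak t$. This contradicts (M4).

*The fibre is irreducible.* Let $y\in V^\circ$ lie in the closed orbit over $c$. Let $R$ be its stabilizer and $N$ its slice representation. In every row of the table, modulo zero weights,
$$\operatorname{Lie}\Gamma\equiv E_1+\tfrac12\sum_j\mathfrak d_j .$$
Indeed, in Family II both $\mathfrak d_j$ are $\operatorname{Lie}\Gamma-E_0$. In Family III both are $\operatorname{Lie}\Gamma$. In Family IV they are $\operatorname{Lie}\Gamma\pm E_0$.

For a central cocharacter $\lambda$ of $R^\circ$, Lemma 4.1 now gives
$$q_\lambda(N)=q_\lambda(T_yV)-q_\lambda(\operatorname{Lie}\Gamma)\le0 .$$
So $\lambda$ acts trivially on $N$, and $R^\circ$ acts through a semisimple group.

Write $N=N^R\oplus N_1$. The Luna stratum of $c$ has codimension at most one, so $\dim N_1/\!/R^\circ\le1$. Hence $\mathbb C[N_1]^{R^\circ}$ is either $\mathbb C$ or generated by one polynomial. That polynomial is irreducible, because a connected semisimple group has no characters. Thus the null cone of $N$ is irreducible. By Luna's theorem, so is the fibre over $c$. ∎

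## 7. The Weyl group: condition (c)

We know that $W'$ is a reflection subgroup of $W^\theta$ with the degrees of $W_K$. We will also use the following observation.

> **(∗)** Let a torus or a finite cyclic group act on $Y$, commuting with $\check G$, preserving $\mu$, and acting trivially on $Q$. Then it acts on general fibres through a $W'$-invariant homomorphism to $\check T_K$.

Indeed, for general $t\in\mathfrak s$, the points over the image of $t$ in $Q$ with $\mu=t$ form a $\check T_K$-torsor. The resulting homomorphism is independent of $t$ by rigidity, and so it is $W'$-invariant. Triviality on $Q$ is automatic for a torus. It is also automatic if $W'$ is self-normalizing in $W^\theta$.

We treat $\mathfrak{sl}_4(\mathbb R)$, $\mathfrak{sp}_4(\mathbb R)$ and $\mathfrak{so}^*(8)$ as algebras $\mathfrak{so}(p,q)$.

**7.1. Cases decided by the degrees.** In Family I, $W_K=W^\theta$. In each of the following cases, the degrees determine the type of $W'$, and that type forms a single conjugacy class:

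- $A_{p-1}A_{q-1}\subset A_{p+q-1}$, for $\mathfrak{su}(p,q)$;
- $A_{2r}\subset D_{2r+1}$, for $\mathfrak{so}^*(4r+2)$;
- $D_m\subset B_m$ with $m\neq2$, for $\mathfrak{sl}_{2m}(\mathbb R)$;
- $A_1A_1\subset G_2$;
- $A_5A_1,D_5\subset E_6$; $\ A_7,D_6A_1,E_6\subset E_7$; $\ D_8,E_7A_1\subset E_8$.

To check this, note that the multiplicity of the degree $2$ is the number of irreducible factors. The largest degree is the largest Coxeter number of a factor.

**7.2. $\mathfrak{so}(p,q)$ with $p\le q$.** Put $a=\lfloor p/2\rfloor$ and $b=\lfloor q/2\rfloor$. The nonzero eigenvalues of $\mu$ are $\pm t_1,\dots,\pm t_{a+b}$, where the $t_i$ are the coordinates on $\mathfrak s$.

If $q-p$ is even, put $\xi=x+y$ for $(x,y)\in\mathbb M(B_p)^2$. If $q-p$ is odd, put $\xi=x-x^*$ for $x\in\mathbb M(A_{2p-1})$, where $*$ is the symplectic adjoint.

In both cases a general $\xi$ has $a$ pairs of nonzero eigenvalues, each with a two-dimensional eigenspace. In the first case this follows from the normal form in §5. In the second, $x+x^*$ is self-adjoint, so its eigenspaces have even dimension. It anticommutes with $\xi$ and has square $-\xi^2$. So the nonzero eigenvalues of $\xi$ also have even-dimensional eigenspaces. Block sums of examples with $p\le2$ give $a$ distinct pairs.

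By (1), $\mu$ agrees with $\xi$ on a hyperplane of the space where $\xi$ acts. When $p=q$, it is instead the compression of $\xi$ to a hyperplane. Either way, these eigenvalues of $\xi$ are eigenvalues of $\mu$. So $W'$ preserves a set of $a$ coordinates up to sign:
$$W'\subset W(B_a)\times W(B_b).$$
If $p$ and $q$ are odd, equality follows from the orders. If both are even, the reflections of $W'$ lie in $W(D_a)\times W(D_b)$, and equality with that group follows from the orders.

If $q-p$ is odd, $W'$ has index two, and we show that it omits a sign change. The deck transformation of $\mathbb M(A_{2p-1})$ preserves $\mu$, negates $f_{\omega_p}$, and fixes the other generators. So $Q\to\mathfrak c$ ramifies along $f_{\omega_p}=0$.

Let $I=\operatorname{im}x=\ker x$, let $u\in U$ be the other coordinate, and let $\varpi$ be the symplectic form. Up to a nonzero scalar, $f_{\omega_p}$ is the restriction to $I$ of $\varpi^{p/2}$, or of $\varpi^{(p-1)/2}\wedge\varpi(u,\cdot)$. If it vanishes, then $I\cap I^\perp\cap u^\perp\neq0$. This subspace is killed by $\mu$.

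So the ramification lies over a hyperplane $t_i=0$, and $W'$ omits a sign change. Hence $W'$ has type $D_aB_b$ or $B_aD_b$. The degrees select the class of $W_K$.

**7.3. $\mathfrak{sp}(p,q)$ and $\mathfrak f_{4(-20)}$.** Here $\mathfrak s=\mathfrak t$. Suppose $s_\alpha\notin W'$. Then $Q\to\mathfrak c$ ramifies along the image of $\{\alpha=0\}$. By Lemma 3.1, a general point $y$ over this divisor has $\mu(y)$ regular.

Let $\delta$ be a reduced local equation of the discriminant. Then $d(\delta\circ\mu)$ vanishes at $y$, so $d\delta_{\mu(y)}\in\check{\mathfrak g}$ fixes $y$. This element is a root vector for $\check\alpha$. It is therefore conjugate into $\operatorname{Lie}\Gamma$.

In both cases, $\operatorname{Lie}\Gamma$ contains no short root vector of $\check{\mathfrak g}$. In the first case such a vector has Jordan type $(3,1,\dots,1)$, while elements of $\operatorname{Lie}\Gamma$ have their nontrivial blocks in pairs. In the second, $\Gamma$ is a long-root $SL_2$.

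So $W'$ contains all short-root reflections of $\check G$, as $W_K$ does. In the first case $W'$ is then a product of groups $W(B_j)$, which is determined by its degrees. In the second it is the preimage of a subgroup of order two under $W\to S_3$, which is unique up to conjugacy.

**7.4. $\mathfrak{so}^*(4r)$ with $r\ge3$.** Choose coordinates in which the roots of $Z_G(A)$ are $\pm(\epsilon_{2i-1}-\epsilon_{2i})$. Put $\gamma_\pm=(1,\dots,1,\pm1)\in X_*(\check T)$. By its degrees, $W'$ is conjugate to the stabilizer of $\gamma_+$ or of $\gamma_-$. The group $W_K$ is in the first class, because $K$ contains the derived group of $Z_G(A)$.

The elements $\gamma_\pm(-1)$ are distinct nontrivial central elements of $\check G$, and $\gamma_+(-1)$ is the element $-1$ of $\Gamma$. Let $\mathbb G_m$ act on $S=U^2$ by $(z,z^{-1})$. By (∗), it acts through a $W'$-invariant cocharacter. The value of this cocharacter at $-1$ is $\gamma_+(-1)$. So $W'$ is in the first class.

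**7.5. $\mathfrak{sp}_{2p}(\mathbb R)$ with $p\ge3$.** The degrees force $W'$ to be conjugate to $S_p$, except that $W(D_3)$ is also possible when $p=4$.

Suppose $W'=W(D_3)$. Consider the subgroup $SO_2\subset SO_{11}$ centralizing $SO_9$, acting on $\mathbb M(B_5)$. By (∗), it acts through a multiple of the cocharacter $2\epsilon_1$. Then $-1\in SO_2$ acts as a central element of $Spin_9$, and so acts trivially on $\mathbb M(B_5)$. This is false.

**7.6. $\mathfrak e_{6(6)}$.** Here $W^\theta$ acts on $\check T_K$ as the Weyl group of $F_4$ acts on its maximal torus. The degrees $2,4,6,8$ leave two classes, of types $B_4$ and $C_4$. Both are self-normalizing.

Stabilizers of torus elements are Weyl groups of centralizers. So only one of the two classes fixes a nontrivial element of $\check T_K$. The group $W_K$ fixes one, because $\pi_1(K)\ne1$. So does $W'$, by (∗) applied to the exchange of the two factors of $Y$.

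**7.7. $\mathfrak f_{4(4)}$.** The degrees $2,2,4,6$ show that $W'$ is the centralizer of a reflection, and so is self-normalizing. For $W_K$, the corresponding root of $\check G$ is short. Suppose that for $W'$ it is long.

Let $\sigma$ be the involution of $\mathfrak e_6$ that fixes $\mathfrak f_4$, acting on the first factor of $Y=\mathbb M(E_6)\times\mathbb M(F_4)$. By (∗), it acts through a $W'$-fixed involution $s\in\check T$. The centralizer of $s$ must have type $C_3A_1$, of dimension $24$. So the fixed locus of $s\sigma$ in the product of the open orbits has dimension at least $24+4=28$.

On the other hand, $s\sigma$ fixes a subalgebra of $\mathfrak e_6$ of dimension $24+12$, which is $\mathfrak{sp}_8$. Elements $x$ of the orbit $3A_1$ satisfy $(\operatorname{ad}x)^4=0$. In $\mathfrak{sp}_8$ this forces $x^2=0$, a locus of dimension $20$. Minimal nilpotents of $\mathfrak f_4$ in $\mathfrak{sp}_6\oplus\mathfrak{sl}_2$ lie in the minimal orbit of one factor, of dimension at most $6$. Since $20+6<28$, we have a contradiction.

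This proves (c) in every case.

## 8. Proofs of the theorems

### 8.1. Condition (d)

If $K$ is semisimple, there is nothing to prove. Otherwise there is one invariant of degree 1, and the following automorphism $\tau$ negates it.

- If $S=U^2$, which includes $\mathfrak{so}(2,q)$ with $q$ even, exchange the two factors. The invariant is the symplectic pairing.
- For $\mathfrak{so}(2,q)$ with $q$ odd, use the deck transformation from §7.2.
- For $\mathfrak{sp}_{2p}(\mathbb R)$, act on $\mathbb M(B_{p+1})$ by a lift of $\operatorname{diag}(-1,\dots,-1,1)$. This commutes with $\Gamma$ and negates the $\mathfrak{so}_2$-component of the moment map.
- In the remaining cases, use an automorphism of $\check G$ that fixes $\Gamma$ and $(e,h,f)$ and negates their one-dimensional joint centralizer in $\check{\mathfrak g}$. For $\mathfrak{su}(r,r+k)$, take the inverse transpose with respect to a nondegenerate $\Gamma\times SL_2$-invariant bilinear form. For $\mathfrak{so}^*(4r+2)$, take a reflection in the centralizing $O_2$. For $\mathfrak e_{6(-14)}$, take a Chevalley involution, whose fixed algebra in the Levi subalgebra $\mathfrak{so}_{10}\oplus\mathbb C$ is $\mathfrak{so}_5\oplus\mathfrak{so}_5$.

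Theorem 3.2 now proves Theorem A, except for $\mathfrak{sl}_{2m+1}(\mathbb R)$.

### 8.2. The case $\mathfrak{sl}_{2m+1}(\mathbb R)$

Here $Y=\{(x,y):x^2=y^2=0\}$ is normal, $\mu=x+y$, and $\check K=Sp_{2m}$. We check directly the two facts used in the proof of Theorem 3.2.

*The complement of $Y_{\rm reg}$ has codimension at least two.* We may assume that $x$ and $y$ have rank $m$. Consider the open set where
$$\operatorname{im}x\cap\ker y=0=\operatorname{im}y\cap\ker x .$$
There, pairs are classified by the conjugacy class of the invertible operator $xy|_{\operatorname{im}x}$. The matrix $\mu$ is regular exactly when this operator is, and that fails only in codimension three. If the operator has characteristic polynomial $P$, then $\mu$ has characteristic polynomial $zP(z^2)$.

The complement of the open set consists of two irreducible divisors, exchanged by $x\leftrightarrow y$. Let $x$ and $y$ be the sums of the odd-numbered and even-numbered simple root vectors. Then $x+y$ is regular nilpotent, so this pair lies on one of the divisors. By symmetry, both divisors meet $Y_{\rm reg}$.

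*We have $Z\cong J_K$.* By the description above, $Z$ is integral of dimension $2m$. A homogeneous cyclic vector identifies $\kappa(c)$ with multiplication by $z$ on $\mathbb C[z]/(zP(z^2))$. Let $\iota$ be the substitution $z\mapsto-z$. The fibre of $J_K$ at $P$ is
$$\{b\in\mathbb C[z]/(P(z^2)):b(z)b(-z)=1\}.$$
The operator $w=z\,b(z)\,\iota$ anticommutes with $z$ and satisfies $w^2=-z^2$. Hence
$$b\mapsto\left(\tfrac12(z+w),\ \tfrac12(z-w)\right)$$
is a graded closed embedding $J_K\to Z$. By dimension it is an isomorphism.

Conjugation by $g(z)\in J$ multiplies $b$ by $g(z)/g(-z)$, which is the homomorphism $J\to J_K$. So Proposition 2.1 gives $\mathbb C[Y]=\mathcal A_X$. Step 4 of Theorem 3.2 identifies the brackets. This completes the proof of Theorem A. ∎

### 8.3. Proof of Theorem B

The generic Borel stabilizer is connected exactly when $M=Z_K(A)$ is connected. In that case $M$ acts trivially on the root spaces of the real roots. It contains $\check\alpha(-1)$ for each real root $\alpha$, so non-proportional real roots are orthogonal.

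This leaves, as simple factors, Family I, the rows of Family II with $\Gamma=Sp_{2r}$, the algebras $\mathfrak{so}(1,q)$, and the algebras $\mathfrak{so}(2,q)$ with $q$ even. In all of these, $S$ is a vector space.

The representation $S_X$ of [BZSV, §4] is built from the colours of even-sphere type. Among our factors there are two such colours for the Hermitian forms of tube type. There is one for $\mathfrak{sp}(r,r)$ and for $\mathfrak{so}(1,2j)$ with $j\ge2$, and there are none otherwise. Each colour contributes the standard representation. So $S=S_X$, and $V=S_X\oplus E$ is the representation $V_X$ of $\check G_X$. Theorem A and (2) give
$$\check M_X=\check G\times^{\check G_X}V_X .$$

Now suppose $K=G^\theta$. By (CN), it remains to show that the Hecke translates of the basic object generate the real Satake category. We argue as in [CDMN].

The component group of each orbit stabilizer is that of a real parabolic subgroup. It is a quotient of $\pi_0(M)$, so it is trivial. Hence the category is generated by the sheaves $\mathrm{IC}^\lambda_{\mathbb R}$ with constant coefficients, for dominant $\lambda\in X_*(A)$.

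Let $T_1\supset A$ be a maximal torus. Then $T_1^\theta$ is a maximal torus of $M$, so it is connected. Therefore $1-\theta$ maps $X_*(T_1)$ onto $X_*(A)$.

By [N2, Corollary 10.6.2], every $\mathrm{IC}^\lambda_{\mathbb R}$ with $\lambda$ in this image occurs in a Hecke translate of the basic object. These translates are semisimple [CN, Corollary 1.5], so it occurs as a direct summand, up to shift. This proves generation, and with it Theorem B. ∎

## References

- [AHV] J. Adams, J.-S. Huang, D. Vogan, *Functions on the model orbit in $E_8$*, Represent. Theory 2 (1998).
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).
- [BFM] R. Bezrukavnikov, M. Finkelberg, I. Mirković, *Equivariant homology and K-theory of affine Grassmannians and Toda lattices*, Compos. Math. 141 (2005).
- [BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Ring objects in the equivariant derived Satake category from Coulomb branches*, Adv. Theor. Math. Phys. 23 (2019).
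- [BK] R. Brylinski, B. Kostant, *Nilpotent orbits, normality, and Hamiltonian group actions*, J. Amer. Math. Soc. 7 (1994).
- [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
- [CDMN] T.-H. Chen, S. Devalapurkar, M. Macerato, D. Nadler, *Relative Langlands duality for linear periods*, arXiv:2610.31771.
- [CM] D. Collingwood, W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, Van Nostrand Reinhold, 1993.
- [CMNO] T.-H. Chen, M. Macerato, D. Nadler, J. O'Brien, *Quaternionic Satake equivalence*, arXiv:2207.04078.
- [CN] T.-H. Chen, D. Nadler, *Real groups, symmetric varieties and Langlands duality*, arXiv:2403.13995.
- [CO] T.-H. Chen, J. O'Brien, *Lorentzian and octonionic Satake equivalence*, preprint.
- [Co] M. Costantini, *On the coordinate ring of spherical conjugacy classes*, Math. Z. 264 (2010).
- [CY] T.-H. Chen, L. Yi, *Singularities of orbit closures in loop spaces of symmetric varieties*, arXiv:2310.20006.
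- [De] S. Devalapurkar, *ku-theoretic spectral decompositions for spheres and projective spaces*, preprint.
- [Gi] V. Ginzburg, *Pointwise purity, derived Satake equivalence, and symplectic duality*, preprint.
- [Kn] F. Knop, *Automorphisms of multiplicity free Hamiltonian manifolds*, J. Amer. Math. Soc. 24 (2011).
- [Ko] B. Kostant, *The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group*, Mosc. Math. J. 12 (2012).
- [KS] F. Knop, B. Schalke, *The dual group of a spherical variety*, arXiv:1702.08264.
- [Lo] I. Losev, *Algebraic Hamiltonian actions*, arXiv:math/0601023.
- [Mc] W. McGovern, *Rings of regular functions on nilpotent orbits II: model algebras and orbits*, Comm. Algebra 22 (1994).
- [N1] D. Nadler, *Matsuki correspondence for the affine Grassmannian*, Duke Math. J. 124 (2004).
- [N2] D. Nadler, *Perverse sheaves on real loop Grassmannians*, Invent. Math. 159 (2005).
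- [Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).
- [YZ] Z. Yun, X. Zhu, *Integral homology of loop groups via Langlands dual groups*, Represent. Theory 15 (2011).
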